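\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[QS charts for triangulated manifolds]{Quasisymmetric charts and dimension distortion\\ for triangulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite simplicial complex which is a closed topological $N$-manifold is locally quasisymmetrically equivalent to $\R^N$. Nothing is assumed about the links. Consequently the Hauptvermutung for manifolds holds in the quasisymmetric category: if $N\neq4$, any two triangulations of a closed $N$-manifold, combinatorial or not, are quasisymmetrically equivalent. This solves a problem of Siebenmann and Sullivan for all triangulations.

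The charts must raise the Hausdorff dimension of certain simplices to at least $N-2$. For a $k$-simplex of this kind whose link is a PL manifold, we show that the bound $N-2$ is sharp and that the critical H\"older exponent of a chart is $k/(N-2)$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Jumps of dimension forced by topology}
A quasisymmetric mapping can raise the Hausdorff dimension of a line, but such lines are rare. Bishop, Hakobyan and Williams \cite{BHW} proved that a quasiconformal map between $D$-regular $D$-Loewner spaces preserves the dimension of almost every Ahlfors regular subset. They also built extremal exceptions in the plane by folding thin tubes. There is a classical situation in which topology forces a jump of dimension, and the problem is whether a quasisymmetric mapping can perform it.

By a \emph{triangulated $N$-manifold} we mean a finite simplicial complex $P$, linearly embedded in a Euclidean space, which is a closed connected topological $N$-manifold. By the work of Cannon and Edwards \cite{Can,Edw}, for $N\geq5$ the links in $P$ need not be spheres, or even manifolds. Call a simplex $\Delta$ \emph{exceptional} if its link has dimension at least $2$ and is not simply connected. Then $1\le\dim\Delta\leq N-4$, and all these values occur. Siebenmann and Sullivan \cite{SS} observed that every topological chart $f:U\to\R^N$ at an interior point of an exceptional simplex satisfies
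\begin{equation}\label{lower}
\mathcal H^{N-2}(f(\Delta\cap U))>0.
\end{equation}
Indeed, otherwise generic $2$-discs would miss $f(\Delta\cap U)$, and the link would be simply connected. So bi-Lipschitz charts do not exist there, and they raised the problem of finding quasiconformal ones. We prove that these always exist.

\begin{theorem}\label{main}
Every point of a triangulated $N$-manifold has a neighborhood which is quasisymmetrically equivalent to an open subset of $\R^N$.
\end{theorem}

The simplest case is the double suspension of a homology $3$-sphere, where the exceptional set is one circle. This case is Question 12 of Heinonen and Semmes \cite{HS}. Even the existence of a H\"older homeomorphism onto $S^5$ was posed as a problem; see \cite[\S5.5]{Se2} and the survey \cite{DPT}. In Theorem \ref{main} exceptional simplices of different dimensions may meet, and their links may be singular themselves.

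\subsection{The Hauptvermutung}
Together with Sullivan's uniqueness theorem \cite{Su}, Theorem \ref{main} has the following consequence.

\begin{corollary}\label{haupt}
Let $N\neq4$, let $P$ be a triangulated $N$-manifold, and let $P'$ be a triangulated or Riemannian manifold. Every homeomorphism $P\to P'$ is a uniform limit of quasisymmetric, hence bi-H\"older, homeomorphisms. In particular, every triangulation of $S^N$ is quasisymmetrically equivalent to the round sphere.
\end{corollary}

The first assertion fails for $N=4$ by a theorem of Donaldson and Sullivan \cite{DS}. It fails for bi-Lipschitz maps when $N\geq5$, by \eqref{lower}. It also does not follow from Ahlfors regularity and linear local contractibility. These suffice for $2$-spheres \cite{BK}, but not in higher dimensions \cite{Se1,HW,PW}.

\subsection{Sharpness of the dimension distortion bound}
Our charts need not distort dimension much more than topology demands.

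\begin{theorem}\label{sharp}
Let $x$ be an interior point of an exceptional $k$-simplex $\Delta$ in a triangulated $N$-manifold, and suppose the link of $\Delta$ is a PL manifold. For every $0<\alpha<k/(N-2)$ there is a quasisymmetric chart $f:U\to\R^N$ at $x$ which is $\alpha$-H\"older. No chart at $x$ is H\"older with exponent greater than $k/(N-2)$. In particular,
$$\inf_f\dim_H f(\Delta\cap U)=N-2,$$
where the infimum is over quasisymmetric charts at $x$.
\end{theorem}

\subsection{Folding tubes}
As in \cite{BHW}, we fold a thin tube inside a thicker one and iterate. There the distortion does not accumulate because the folding is conformal on the thin tube. In the higher dimensional construction of Balogh, Tyson and Wildrick \cite{BTW}, the generating map is a similarity on the pieces where one iterates. Our tubes are wild, and neither device is available. Instead we show that a tube can be folded at an arbitrarily small scale, close to a fixed polyhedron of codimension two, with local distortion \emph{independent of the scale}. Between two foldings there is then room to remove the accumulated distortion by Nash's twists \cite{Na}.

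The folding rests on a periodicity statement for wild arcs, Lemma \ref{block}. Its proof uses handle trading as in codimension one splitting theory, and a replacement of discs by acyclic complexes which is modelled on Cannon's gropes and Quillen's plus construction. The device of making choices according to finitely many local types is familiar from the work of Tukia and V\"ais\"al\"a.

Section \ref{prelim} collects definitions and quoted results. Section \ref{general} states the folding theorem and proves the lemma which removes distortion. The results above are deduced in Section \ref{proofs}. The folding theorem is proved in Sections \ref{tube} and \ref{walls}, and Section \ref{open} contains some questions.

\section{Cones and mappings}\label{prelim}
\subsection{Quasisymmetric mappings}
An embedding $f$ is \emph{quasisymmetric} (QS) if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $|x-y|\le a|x-z|$ implies $|fx-fy|\leq\eta(a)|fx-fz|$. We put
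$$H_f(x)=\limsup_{\rho\to0}\frac{\sup_{|x-y|\leq\rho}|fx-fy|}{\inf_{|x-y|\geq\rho}|fx-fy|},$$
and $H(B)=\|B\|\|B^{-1}\|$ for a matrix $B$. An embedding of an open subset of a polyhedral $N$-manifold in $\R^N$, $N\geq2$, with bounded $H_f$ is locally QS; see \cite[\S6]{HK} and \cite[Theorem 9.8]{HKST}. A locally QS homeomorphism of compact connected spaces is QS and bi-H\"older \cite{TV1}.

An \emph{LQC manifold} is one with locally quasiconformal transition maps. A metric space covered by QS charts is an LQC manifold, and LQC homeomorphisms between such spaces are locally QS.

\subsection{Cones}
Let $Z$ be the link of a $k$-simplex in a triangulated $N$-manifold. It is a homology manifold with the homology of $S^{N-k-1}$. Realize $Z$ in a standard simplex and put
$$cZ=\{w=rz: r\geq0,\ z\in Z\},\qquad X_k=\R^k\times cZ .$$
Points of $X_k$ are written $(t,w)$, and $T(a)=\{r<a\}$, $\overline T(a)=\{r\leq a\}$. A neighborhood of an interior point of the simplex is bi-Lipschitz equivalent to a neighborhood of $0$ in $X_k$.

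\subsection{Results from topology}
\begin{theorem}[\cite{Can,Edw}]\label{CE}
If $\dim Z\geq3$, then $\R\times cZ$ is a topological manifold.
\end{theorem}

\begin{theorem}[\cite{Su}, {\cite[\S4]{TV2}}]\label{Sul}
Let $f:M\to M'$ be a homeomorphism of LQC manifolds without boundary, of dimension other than $4$, which is LQC near a closed set $C$. Then $f$ can be approximated, within any positive continuous function, by LQC homeomorphisms equal to $f$ on $C$. The same holds in the locally bi-Lipschitz category.
\end{theorem}

\begin{theorem}[{\cite[Essays I, IV, V]{KS}}]\label{smooth}
Two smooth structures on a manifold $M$ without boundary, $\dim M\geq5$, which agree near a closed set $C$ have a natural difference class in $[M\ \mathrm{rel}\ C,TOP/O]$. If it vanishes and $D$ is compact, there is an isotopy with compact support in $M\setminus C$ from the identity to a map which, near $C\cup D$, is a diffeomorphism from one structure to the other. The space $TOP/O$ is a simply connected infinite loop space with finite homotopy groups.
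\end{theorem}

\begin{theorem}[Open collar theorem \cite{Si}]\label{collar}
Let $U$ be a manifold of dimension at least $5$ with boundary $(F\times0)\cup(\partial F\times[0,\infty))$, where $F$ is compact and connected. Suppose $F\to U$ is a homotopy equivalence, and $U$ has a basis of connected neighborhoods of infinity whose inclusions induce isomorphisms on $\pi_1$. Then $U\cong F\times[0,\infty)$ relative to the boundary.
\end{theorem}

\begin{theorem}[{\cite[\S2]{Hu}}]\label{Hud}
Let $\delta$ be a compact neat submanifold of codimension at least $3$ in a smooth manifold $W$. Every smooth concordance $(\delta,\partial\delta)\times[0,1]\to(W,\partial W)\times[0,1]$ starting at the inclusion extends to a compactly supported diffeomorphism of $(W,\partial W)\times[0,1]$ which is the identity on $W\times0$.
\end{theorem}

We also use transversality, general position, handles, collars and isotopy extension in topological manifolds \cite{KS,FQ,EK}.

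\section{A general folding theorem}\label{general}
Let $X=\R\times cZ$ have dimension $n\geq5$. Let $L=\{r=0\}$ and $\tau(t,w)=(t+1,w)$. A \emph{face} is a closed face of the grid of unit cubes. All our charts come from the following theorem, whose point is that $C_0$ does not depend on $\ell$.

\begin{theorem}\label{fold}
There are an embedding $e:X\to\R^n$ with $e\tau=e+v$ for some $v\in\Z^n$, a union $\Sigma$ of $(n-2)$-faces whose closed $1$-neighborhood lies in $e(T(1))$, and a constant $C_0$ with the following property. For every large integer $\ell$ there is an integer $p\in[\ell/C_0,C_0\ell^{n-2}]$, and for each $s\geq C_0$ a homeomorphism $G$ of $X$, such that
\begin{enumerate}
\item $G\tau^p=\tau G$, and $G(t,w)=(t/p,w/s)$ for $r\geq s$;
\item $g=eGe^{-1}$ maps $e(T(4))$ smoothly into the $1/\ell$-neighborhood of $\Sigma$, with
\begin{equation}\label{gbounds}
\|\ell Dg\|,\ \|(\ell Dg)^{-1}\|,\ \|\ell D^2g\|\leq C_0 .
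\end{equation}
\end{enumerate}
\end{theorem}

Call a smooth local diffeomorphism $u$ \emph{$C$-controlled} if $H(Du)\leq C$ and $\|D^2u\|\leq C\|Du\|$ at every point.

\begin{lemma}\label{clean}
There is $K=K(N)$, and for every $C$ there is $C'=C'(C,N)$, such that the following holds. Let $\Sigma\subset\R^N$ be a union of $(N-2)$-faces, and let $u$ be a $C$-controlled map to $\R^N$ defined near the closed $1$-neighborhood of $\Sigma$. Then there is a diffeomorphism $h$ of $\R^N$, supported in that neighborhood, such that $|h-\id|$, $\|Dh\|$, $\|Dh^{-1}\|$, $\|D^2h\|\leq C'$ and $H(D(uh))\leq K$ on $\Sigma$.
\end{lemma}

\begin{proof}
First consider one face $Q$ of dimension at most $N-2$, and one smooth local diffeomorphism $u$ with $H(Du)<K'$ on $\partial Q$. We find $h$, compactly supported in a given neighborhood of the open face, with $H(D(uh))\leq K''(K',N)$ on $Q$.

Let $\chi:Q\to[0,1]$ be smooth, compactly supported in the open face, and equal to $1$ where $H(Du)\geq K'$. Let $\lambda$ be twice the Hilbert--Schmidt norm of $Du$. On $Q$ write the positive definite form $\lambda^2|dx|^2-|du|^2$ as a finite sum $\sum a_i^2\,dl_i^2$, with $a_i$ smooth and $l_i$ linear \cite{Na}. Successively add to $u|Q$ the twists
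$$\mu_i^{-1}\chi a_i\,(\nu_1\cos\mu_il_i+\nu_2\sin\mu_il_i),$$
where $\nu_1,\nu_2$ are orthonormal normal fields of the current immersion. For $1\ll\mu_1\ll\mu_2\ll\cdots$, the induced metric is as close as we like to $(1-\chi^2)|du|^2+\chi^2\lambda^2|dx|^2$. This is comparable to $\lambda^2|dx|^2$. Each twist is a small normal graph, so it lifts through $u$ to an isotopy of $Q$. The new immersion is therefore $uh_1|Q$, for a diffeomorphism $h_1$ supported near $\operatorname{supp}\chi$.

Let $B$ be the block of $D(uh_1)$ in the directions normal to $Q$. Let $O$ be the isometric factor in the polar decomposition of the component of $B$ orthogonal to $uh_1(Q)$. Take a second cutoff $\chi'$, equal to $1$ on $\operatorname{supp}\chi$ and on $Q\cap\operatorname{supp}h_1$. The linear homotopy from $B$ to $(1-\chi')B+\chi'\lambda O$ keeps the full derivative invertible. By the tubular neighborhood theorem this change is realized by a compactly supported diffeomorphism $h_2$ fixing $Q$. All singular values of $D(uh_1h_2)$ on $Q$ are comparable to $\lambda$, as required. For a vertex only this last step is used, with $\chi'=1$.

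Now induct on the dimension of the faces of $\Sigma$, using disjoint neighborhoods of the open faces of each dimension. At each stage the current map is controlled, with a constant depending only on $C$ and $N$. By the Arzel\`a--Ascoli theorem there are finitely many models $\tilde u$ such that near each face, after translation and scaling, $\|Du(D\tilde u)^{-1}-I\|\leq1/3$ for some model. Use the diffeomorphism constructed for that model. This at most doubles $K''$. Only finitely many diffeomorphisms occur, which gives $C'$.
\end{proof}

\section{Proofs of Theorem \ref{main}, Corollary \ref{haupt} and Theorem \ref{sharp}}\label{proofs}
In this section we assume Theorem \ref{fold}.

\begin{lemma}\label{step}
Let $k\geq1$ and $\dim Z\geq3$. Suppose every point of $X_k$ with $r>0$ has a QS chart. Then there is an embedding $f:T(2)\to\R^N$ with bounded $H_f$.
\end{lemma}

\begin{proof}
We fold along the $k$ coordinate directions in turn. A map is \emph{periodic} if it intertwines a finite index subgroup of $\Z^k$ with a group of translations.

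\emph{Step 1: the generating map.} Write $X_k=X\times\R^{k-1}$, so $n=N-k+1$. Put $\kappa=e\times\id$, replace $\Sigma$ by $\Sigma\times\R^{k-1}$, and give $X_k$ the smooth structure induced by $\kappa$.

The cyclic permutation of $t_1,\dots,t_k$ carries this structure to another one. On $T(4)/\Z^k$ the two differ by a class in $[\R^k/\Z^k,TOP/O]$. The $q$-fold expansion of the torus multiplies $i$-dimensional cohomology by $q^i$, so this class dies in a finite cover. Theorem \ref{smooth} gives a periodic homeomorphism $\Pi$ which is the permutation outside $T(4)$ and a diffeomorphism near $\overline T(3)$. It does not depend on $\ell$.

Take $s=(p\ell^{k-1})^{1/k}$ in Theorem \ref{fold}, and replace $G$ by $(G\times\ell^{-1}\id)\Pi$. Then $g=\kappa G\kappa^{-1}$ satisfies (2) on $\kappa(T(3))$, with a new $C_0$ independent of $\ell$. For $r\geq s$ we have $G=A^{-1}$, where $A$ is linear, multiplies $w$ by $s$, and satisfies $A^k=s^k\id$. In particular the maps $s^{-j}A^j$ are uniformly bi-Lipschitz.

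\emph{Step 2: the fundamental shell.} By hypothesis $\{r>0\}$ is an LQC manifold. Theorem \ref{Sul}, applied on a quotient, gives a periodic homeomorphism $\zeta$ of $X_k$, equal to the identity outside $\{1<r<3\}$, such that $\kappa\zeta$ is LQC on that set. Replace $\kappa$ and $G$ by $\kappa\zeta$ and $G\zeta$. Since $G(T(3))\subset T(1)$, this does not change $g$ on $\kappa(T(3))$.

Now $\kappa G$ is LQC near $\{r=2\}$, where it equals $g\kappa$, and near $\{r=2s\}$, where it equals $\kappa A^{-1}$. Apply Theorem \ref{Sul} again, changing $G$ periodically and only in $\{2+\eps<r<2s-\eps\}$ for some $\eps>0$. We obtain
\begin{equation}\label{shell}
\kappa G\text{ is LQC near }\{2\leq r\leq2s\}.
\end{equation}
Let $\Omega=\kappa(T(2+\eps))$.

\emph{Step 3: iteration.} Put $C_1=2KC_0^2$ and $u_0=\id$ on $\Omega$. If $u_j$ is $C_1$-controlled on $\Omega$, take $h_j$ from Lemma \ref{clean} and set
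$$u_{j+1}=u_jh_jg .$$
The map $\hat u=u_jh_j$ is $C_2$-controlled, with $C_2$ independent of $j$ and $\ell$. So for large $\ell$ we have $H(D\hat u)\leq2K$ within distance $1/\ell$ of $\Sigma$. Evaluating the derivatives of $\hat u$ at $g(y)$, we get from \eqref{gbounds}
$$H(Du_{j+1})\leq C_1,\qquad \|Du_{j+1}\|\geq\frac{\|D\hat u\|}{C_0\ell},\qquad
\|D^2u_{j+1}\|\leq\Big(\frac{C_2C_0^2}{\ell^2}+\frac{C_0}{\ell}\Big)\|D\hat u\|.$$
Hence $u_{j+1}$ is again $C_1$-controlled if $\ell$ is large. Also
\begin{equation}\label{decay}
\|Du_j\|\leq(C_3/\ell)^j,
\end{equation}
with $C_3$ independent of $\ell$. Fix a large $\ell>2C_3$. From now on constants may depend on $\ell$.

By periodicity, points of $\kappa(\overline T(2))$ at bounded distance are joined by paths of bounded length in $\Omega$. Combining this with the inverse function theorem, we get the following for given $R,c>0$.
\begin{itemize}
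\item[$(*)$] If $E\subset\kappa(\overline T(2))$ has diameter at most $R$ and $y\in E$, then $\operatorname{diam}u_j(E)\lesssim\|Du_j(y)\|$. If also $B(y,c)\subset E$, then $u_j(E)$ contains a ball about $u_j(y)$ of radius comparable to $\|Du_j(y)\|$.
\end{itemize}

\emph{Step 4: the limit.} The homeomorphisms $\varphi_j=\kappa^{-1}h_j\kappa GA$ are supported in $T(2)$. They move points a uniformly bounded distance, and their inverses are uniformly equicontinuous. Let $f_0=\kappa$ and $f_{j+1}=f_jA^{-j}\varphi_jA^j$. By induction,
\begin{equation}\label{formula}
f_j=u_j\kappa A^j,\qquad f_{j+1}=u_jh_j\,\kappa G\,A^{j+1}\qquad\text{on }A^{-j}T(2+\eps).
\end{equation}
By $(*)$ and \eqref{decay}, $|f_{j+1}-f_j|\lesssim2^{-j}$. Moreover $|f_{j+1}^{-1}-f_j^{-1}|\lesssim s^{-j}$. So $f_j$ converges to a homeomorphism $f:X_k\to\kappa(X_k)$.

Near a point with $2s^{-j-1}<r\leq2s^{-j}$ we have $f=f_{j+1}$. There $H_f$ is bounded independently of $j$, by \eqref{formula}, \eqref{shell} and periodicity.

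Finally let $r(x)=0$. Given a small $\rho$, choose $j$ with $\rho\simeq s^{-j}$ and $A^jB(x,\rho)\subset T(2)$. On this ball $f=u_j\kappa\Gamma_jA^j$, where
$$\Gamma_j^{-1}=\lim_{i\to\infty}(A^{-i}\varphi_{j+i}^{-1}A^i)\cdots(A^{-1}\varphi_{j+1}^{-1}A)\varphi_j^{-1}.$$
The $i$th factor moves points by $O(s^{-i})$ and has a modulus of continuity independent of $j$. So the maps $\Gamma_j^{-1}$ are uniformly equicontinuous and have bounded displacement. Thus $E=\kappa\Gamma_jA^jB(x,\rho)$ satisfies both hypotheses of $(*)$ at the image of $x$, with fixed $R$ and $c$. This bounds $H_f(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $N\leq4$ all links are PL spheres (by the Poincar\'e conjecture when $N=4$), and there are bi-Lipschitz charts. Let $N\geq5$. We treat the interior points of $k$-simplices by descending induction on $k$. If $\dim Z\leq2$, then $Z$ is a PL sphere and there is nothing to prove. Otherwise, after translation and dilation, the points of $X_k$ with $r>0$ correspond to interior points of larger simplices. So they have QS charts, and for $k\geq1$ Lemma \ref{step} applies.

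Let $k=0$. Choose a locally flat ball around the vertex of the manifold $cZ$, and a dilation $D$ which maps it into its interior. By the annulus and stable homeomorphism theorems \cite{KS,FQ}, $(cZ\setminus0)/D$ is homeomorphic to $S^{N-1}\times S^1$. By Theorem \ref{Sul} the homeomorphism may be taken LQC. It lifts and extends to a homeomorphism $f:cZ\to\R^N$ with $fD=f/2$. By compactness of the quotient and this self-similarity, $H_f$ is bounded, including at the vertex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{haupt}]
Both $P$ and $P'$ are covered by QS charts. Apply Theorem \ref{Sul} and compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Here $\{r>0\}$ is a Lipschitz manifold, so Step 2 can be carried out with locally bi-Lipschitz maps. We have
$$s^k=p\ell^{k-1}\leq C_0\ell^{N-2}.$$
Hence $C_3/\ell\leq s^{-\alpha}$ for large $\ell$. By \eqref{decay} and \eqref{formula}, the local Lipschitz constant of $f$ is $O(r^{\alpha-1})$. Two points at small distance $d$ are joined by two radial segments of length $O(d)$ and a path of length $O(d)$ in $\{r\geq d\}$. Integrating along these shows that $f$ is $\alpha$-H\"older. Thus $\dim_Hf(\Delta\cap U)\leq k/\alpha$. The remaining assertions follow from \eqref{lower}.
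\end{proof}

\section{Stretching tubes and the proof of Theorem \ref{fold}}\label{tube}
A \emph{block} is a product $V=F\times[0,b]$, where $F\subset\R^{n-1}$ is a compact connected smooth domain, topologically embedded in $X$ so that its \emph{side} $\partial F\times[0,b]$ misses $L$. A map of the form $(x,y)\mapsto(x,\lambda(y))$, with $\lambda$ increasing, is \emph{vertical}. Given $\rho$, the \emph{tube over} an interval $I\subset L$ is $I\times\{r\leq\rho\}$.

The next lemma says that a block can be made arbitrarily tall while the wild line inside it keeps bounded local complexity. It is proved in Section \ref{walls}.

\begin{lemma}\label{block}
For every block $V$ there are homeomorphisms $\Lambda_\ell:V\to F\times[0,b+\ell]$, $\ell=1,2,\dots$, which are vertical on $\partial V$, a number $\rho>0$, and finitely many disjoint closed intervals $I_\mu\subset L$ with tubes inside $V$, such that:
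\begin{enumerate}
\item At points of $V\cap\overline T(\rho)$ not over the interior of any $I_\mu$, the difference $\Lambda_\ell-\Lambda_1$ is an integer vector.
\item For each $\ell$, each $I_\mu$ can be divided into finitely many intervals with this property. The restrictions of $\Lambda_\ell$ to their tubes, with $t$ rescaled affinely to $[0,1]$, belong up to integer translations to a finite list independent of $\ell$.
\end{enumerate}
\end{lemma}

A family of embeddings $E_\ell:X\to\R^n$, $\ell\geq2$, has \emph{finite type} if for some $\rho>0$ the \emph{pieces} $E_\ell\tau^j|_{[0,1]\times\{r\leq\rho\}}$, for all $\ell$ and $j\in\Z$, form finitely many classes modulo $\Z^n$. These classes are the \emph{types}. We also require $E_\ell\tau^{p_\ell}=E_\ell+v_\ell$ for some $p_\ell\geq1$ and $v_\ell\in\Z^n$. Note that $\rho$ can be decreased at will.

Given an interval $J\subset(0,1)$, consider the increasing function fixing $0$ which has slope $1$ off $J+\Z$ and lengthens each translate of $J$ affinely by $\ell-1$. Let $\sigma_{i,\ell}:\R^n\to\R^n$ apply this function to the $i$th coordinate.

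\begin{lemma}\label{stretch}
Let $(E_\ell)$ have finite type with radius $\rho$, and let $1\le i\leq n$, $\eps>0$. There are an interval $J\subset(\frac12-\eps,\frac12+\eps)$, homeomorphisms $\xi_\ell$ supported in $T(\rho)$ and commuting with $\tau^{p_\ell}$, and increasing homeomorphisms $\gamma_\ell$ of $\R$ with $\gamma_\ell(t+p'_\ell)=\gamma_\ell(t)+p_\ell$ for some integers $p'_\ell$, such that the family $\sigma_{i,\ell}E_\ell\,\xi_\ell(\gamma_\ell\times\id)$ has finite type.
\end{lemma}

\begin{proof}
Choose $c$ near $\frac12$ so that the hyperplanes $\{x_i\in c+\Z\}$ miss all the points $E_\ell(j,0)$, $j\in\Z$. For each type, the image of the axis meets the hyperplanes in a compact subset of the interior of the image of the piece. Cover this set by the interiors of finitely many disjoint compact connected smooth domains $F$, lying in the hyperplanes and in that interior.

Take $J$ to be a short interval about $c$, the same for all types. Thickening the domains $F$ across the slabs $\{x_i\in J+\Z\}$ then gives blocks inside the piece. They contain all points of a thin tube about its axis which lie in the slabs. Blocks of different pieces are disjoint, because $E_\ell$ is an embedding.

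On each block replace $\sigma_{i,\ell}$ by the corresponding translate of $\Lambda_{\ell-1}$. The two maps agree on the top and bottom and are vertical on the side. So we can interpolate linearly between them over a thin outer collar of $F$. Make all choices according to type. This gives a homeomorphism $\sigma'_\ell$ of $\R^n$, and we define $\xi_\ell$ by $\sigma'_\ell E_\ell=\sigma_{i,\ell}E_\ell\xi_\ell$.

Divide $\R$ at the integers and at all division points supplied by Lemma \ref{block}(2), including the endpoints of the $I_\mu$. Let $\gamma_\ell$ map consecutive unit intervals affinely onto the resulting intervals. Pass to a smaller radius, independent of $\ell$. The intervals inside the $I_\mu$ give finitely many types, by (2). For any other interval, compare $\sigma'_\ell$ on its tube with the map constructed for the same piece with stretching factor $2$. By (1) the difference is continuous and integer valued, hence constant. So these intervals also give finitely many types.
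\end{proof}

\begin{proof}[Proof of Theorem \ref{fold}]
\emph{Step 1: the embedding $e$.} Remove an open ball and a point from the interior of a top simplex of the suspension of $Z$. The remainder is simply connected and has the homology of its boundary $S^{n-2}$. Its product with $S^1$ is a manifold by Theorem \ref{CE}, and an open collar by Theorem \ref{collar}. Putting the ball back, we see that $S^1\times cZ$ embeds in $S^1\times\R^{n-1}$ by a map which is an isomorphism on $\pi_1$. Lifting gives $e$ with $e\tau=e+v$.

Multiply $e$ by a large integer, so that $e(T(\frac12))$ contains the $4n$-neighborhood of $e(L)$. Consider the graph formed by the lines through the centers of the unit cubes parallel to the axes. The set $e(L)$ has topological dimension one, so it separates no domain. Hence we can move it off this graph by a small $v$-periodic isotopy.

Choose $\rho_0,\eps>0$ so that every point of $e(\overline T(\rho_0))$ has at least two coordinates outside $(\frac12-\eps,\frac12+\eps)+\Z$. Let $\mathcal Q$ be the union of the unit cubes meeting $e(\overline T(\rho_0))$. For small $\rho_0$, its closed $1$-neighborhood lies in $e(T(\frac12))$. Let $\Sigma$ be its $(n-2)$-skeleton.

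\emph{Step 2: stretching.} Apply Lemma \ref{stretch} for $i=1,\dots,n$, starting with the constant family $e$ and radius $\rho_0$. We get a family
$$E_\ell=\sigma_\ell\,e\,q_\ell,\qquad \sigma_\ell=\sigma_{n,\ell}\cdots\sigma_{1,\ell},$$
of finite type with some radius $\rho<\rho_0$. Here $q_\ell\tau^p=\tau q_\ell$ for some $p=p(\ell)$, and $q_\ell=\gamma\times\id$ outside $T(\rho_0)$ for some increasing $\gamma$. Precompose $q_\ell$ with $(t,w)\mapsto(t,\rho w/7)$, so that the radius becomes $7$.

By the choice of $\eps$, the set $E_\ell(T(7))$ lies within distance $1$ of $\ell\Sigma$. Also $E_\ell\tau^p=E_\ell+\ell v$. The images of the pieces have disjoint interiors, bounded diameters, and volumes bounded below. Hence $\ell\lesssim p\lesssim\ell^{n-2}$.

\emph{Step 3: smoothing.} Compare the smooth structures induced on $X$ by $e$ and by $E_\ell$. The sets $\{|t-j|<\frac12,\ r<7\}$ are contractible. By Theorem \ref{smooth}, after precomposing $q_\ell$ with homeomorphisms supported in them, the structures agree near $\{|t-j|\leq\frac14,\ r\leq6\}$.

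Next work in $\{j<t<j+1,\ r<6\}$, relative to the part where $|t-j-\frac12|\geq\frac14$. The difference class lies in $\pi_1(TOP/O)=0$. So a second correction makes the structures agree near $\overline T(5)$.

Choose each correction according to the types of the pieces involved. Finite type and the period are then preserved. Therefore the first two derivatives of $E_\ell e^{-1}$, and the inverse of the first, are bounded on $e(T(4))$ independently of $\ell$.

\emph{Step 4: cutting off.} The map $\ell^{-1}\sigma_\ell$ is isotopic to the identity through $\Z^n$-periodic homeomorphisms which preserve every unit cube. By isotopy extension it agrees on $\mathcal Q$ with a $v$-periodic homeomorphism $\chi$ supported in $e(T(\frac12))$. Put $G=e^{-1}\chi eq_\ell$. On $T(7)$ we have $eG=\ell^{-1}E_\ell$, which gives (2).

For $r\geq\frac12$ we have $G^{-1}(t,w)=(\gamma^{-1}(t),7w/\rho)$. Let $s\geq7/\rho$, and redefine $G^{-1}$ to be $(pt,sw)$ for $r\geq1$. On $\frac12\leq r\leq1$, interpolate its $t$ and $r$ coordinates linearly in $r$. This gives (1) and does not change $G$ on $T(7)$.
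\end{proof}

\section{Walls and the proof of Lemma \ref{block}}\label{walls}
Fix a block $V$ with bottom $F_0$ and top $F_1$, and let $\pi=\pi_1V$. Homology has coefficients in $\Z\pi$ unless stated otherwise. For $Y\subset V$ write $Y^\circ=Y\setminus L$. We shall find a collar of $F_0$ which embeds in itself by a map that only slides points along the tube about $L$. Iterating this embedding will give the maps $\Lambda_\ell$.

\subsection{Walls and trading}
A \emph{wall} is a compact bicollared set $S\subset V\setminus(F_0\cup F_1)$ which divides $V$ into compact \emph{halves} $Y\supset F_0$ and $Y'\supset F_1$, and has these properties:
\begin{itemize}
\item near the side of $V$ it is a level set $F\times\{c\}$;
\item $S^\circ$ is an $(n-1)$-manifold;
\item $S\cap L$ is finite, and near each of these points $S$ is a slice $\{t=\text{const}\}$.
\end{itemize}
There is a wall in every horizontal slab. Indeed, approximate the height by a function which near $L$ is a piecewise linear function of $t$, and apply transversality away from $L$. Walls and their halves are compact ANRs. Excision and duality give, for any coefficient module,
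\begin{equation}\label{dual}
\begin{gathered}
H_i(Y,F_0)\cong H_{i+1}(Y',S),\\
H^i(Y,F_0)\cong H_{n-i}(Y,S),\qquad H^i(Y,S)\cong H_{n-i}(Y,F_0),
\end{gathered}
\end{equation}
and likewise with the halves interchanged.

We may move $S$ into a half across a collar together with either a handle missing $L$, or a \emph{ball} $\{|t-t_0|\leq\eps,\ r\leq\eps\}$. This is \emph{trading}. We write $S_1$ for the new wall and $\nu$ for the region between $S$ and $S_1$. Up to homotopy, a $j$-handle adds a $j$-cell to $(\nu,S)$ and an $(n-j)$-cell to each of $(\nu,S_1)$ and $(\nu^\circ,S_1^\circ)$. A ball adds a $0$-cell to $(\nu,S)$, an $n$-cell to $(\nu,S_1)$, and nothing to $(\nu^\circ,S_1^\circ)$. We use four facts.
\begin{itemize}
\item[(a)] A finite relative complex of dimension less than $n/2$, mapped into $(Y^\circ,S^\circ)$, can be traded cell by cell. This is general position.
\item[(b)] Let $W$ be a $2j$-manifold, $j\geq3$, which is $1$-connected relative to a part of its boundary. Double points of $j$-discs with boundary in that part can be removed by a homotopy of pairs. One joins a double point to the boundary along both sheets and pushes it out across a half-disc \cite[Chapter 4]{Wa}.
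\item[(c)] Cells of dimension at most $2$ can be traded even if they meet $L$. Since $Z$ is connected, the $1$-skeleton of a fine subdivision can be moved off $L$. Fill the triangles near $L$ by cones to distinct points of $L$. Trade balls at these points, and then the rest by (a).
\item[(d)] Trading balls and handles of index at most $j\le n-3$ from one half preserves $i$-connectedness of the other half relative to the wall, for $i<n-j$. Also $\pi_1S_1\cong\pi_1\nu$.
\end{itemize}

A wall is \emph{good} if it is connected and $\pi_1S\to\pi$ is an isomorphism. Every slab contains a good wall. To see this, work in the slab and use (c) to make $S\to Y$ an equivalence of fundamental groupoids. By van Kampen's theorem, $Y'\to V$ is then one too. Now do the same in $Y'$.

By van Kampen's theorem again, the halves of a good wall, and the region between two disjoint good walls, have fundamental group $\pi$. By \eqref{dual} and the Hurewicz theorem, both halves are $2$-connected relative to $S$.

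\subsection{Discs which miss the line}
Discs of dimension $3$ or more cannot in general be moved off $L$. The following lemma is a substitute.

\begin{lemma}\label{discs}
Let $Y$ be either half of a good wall $S$. Suppose $(Y,S)$ is $(j-1)$-connected, where $3\leq j\leq(n+1)/2$. By trading balls and handles of index less than $j$ from $Y$, we can keep these properties and achieve the following. For the region $M\subset Y$ between $S$ and some other wall, $(M^\circ,S^\circ)$ is $1$-connected and $\pi_j(M^\circ,S^\circ)\to H_j(Y,S)$ is onto.
\end{lemma}

\begin{proof}
Choose finitely many maps $a:(D^j,\partial D^j)\to(Y,S)$ which generate $H_j(Y,S)$ and miss $F_0\cup F_1$. Choose a good wall beyond their images, and let $M$ be the region between it and $S$. Then $M\cap L$ is a finite union of arcs, and $\pi_1M^\circ$ is finitely generated.

We make two preliminary trades. First, trade a ball on each arc, with a $1$-handle joining it to $S$. Second, trade a $1$-handle along each generator of $\pi_1M^\circ$, and cancel it by a $2$-cell in $M$ using (c). This cell exists because $\pi_1S\to\pi_1M$ is onto. The inclusion $S\to\nu$ is a homotopy equivalence, and by (d) and duality so is $S_1\to\nu$. Thus the homotopy type of $(Y,M,S)$ is unchanged. We may therefore assume that every arc of $M\cap L$ has an end on $S$, and that $(M^\circ,S^\circ)$ is $1$-connected.

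Let $\mathcal T=M\cap\overline T(\rho)$ be the union of thin tubes over the arcs. Let $Z_0$ be $Z$ minus an open top simplex; it is acyclic. For each $a$, write $D^j=D_0\cup E$, where $E$ is a polyhedral neighborhood of $a^{-1}(L)$ mapped into $\mathcal T$, and $D_0$ is the closure of its complement. We have $\dim(D_0\cap E)<j\leq\dim Z$. So after a homotopy $a$ has the form $(t(x),\rho z(x))$ on $D_0\cap E$, with $z$ a PL map to $Z_0$, while still $a(D_0)\subset M^\circ$ and $a(E)\subset\mathcal T$. Form
$$\hat D=D_0\cup(E\times Z_0),$$
glued along the graph of $z$. Map $\hat D$ into $M^\circ$ by $a$ on $D_0$, and by $(x,z)\mapsto(t(a(x)),\rho z)$ on $E\times Z_0$.

The projection $\hat D\to D^j$ is an integral homology equivalence, also over $\partial D^j$. Since the cone is contractible, our map is homotopic in $(M,S)$ to the projection followed by $a$. The group $\pi_1\hat D$ is normally generated by the fundamental groups of fibers $\{x\}\times Z_0$, one for each component of $E$.

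Attach all the complexes $\hat D$ to $S^\circ$ along their parts over $\partial D^j$. Each chosen fiber can be slid along $\mathcal T$ into $S^\circ$. Attach a cylinder $Z_0\times[0,1]$ recording this homotopy. Attach also a $2$-cell whose boundary runs once along the cylinder and returns through $\hat D\cup S^\circ$. Since $(M^\circ,S^\circ)$ is $1$-connected, it can be chosen to map into $M^\circ$. We obtain a finite relative complex $(B^\circ,S^\circ)$ mapped to $M^\circ$. Put $B=B^\circ\cup_{S^\circ}S$.

The far end of each cylinder is null-homotopic in $S$, and the $2$-cell kills the loop added by the cylinder. Hence $\pi_1B\cong\pi$. As $Z_0$ is acyclic, each cylinder and its $2$-cell together contribute no homology. So $H_*(B,S)$ is concentrated in degree $j$, and it maps onto $H_j(Y,S)$. Thus $B\to Y$ is $j$-connected.

Trade the relative $(j-1)$-skeleton of $(B^\circ,S^\circ)$ inside $M^\circ$, by (a). Let $Y_1$ and $M_1$ be what remains of $Y$ and $M$. Then $S_1$ is good, $(Y_1,S_1)$ is $(j-1)$-connected, and $(M_1^\circ,S_1^\circ)$ is $1$-connected. The module $H_j(Y_1,S_1)=H_j(Y,\nu)$ is generated by the $j$-cells of $B^\circ$, which give elements of $\pi_j(M^\circ,\nu^\circ)$. Finally, $(\nu^\circ,S_1^\circ)$ is $(n-j)$-connected and $j\leq(n-j)+1$. By homotopy excision \cite[Theorem 4.23]{Ha}, $\pi_j(M_1^\circ,S_1^\circ)\to\pi_j(M^\circ,\nu^\circ)$ is onto.
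\end{proof}

\subsection{A self-embedding which kills homology}
Let $Y$ be the lower half of a wall $S$. Choose a collar $S\times[0,1]\subset Y\setminus F_0$ of $S=S\times1$ which is vertical near the side. Near $L$ let it consist of tubes over intervals $I_\mu$, with collar lines parametrized affinely by $t$. Let $\psi_0:Y\to Y$ halve the collar parameter. An embedding $\psi:Y\to Y\setminus S$ is \emph{admissible} if it equals $\psi_0$ near $L$, $F_0$ and the side, $\psi(Y^\circ)\subset Y^\circ$, and $\psi(S)$ is bicollared.

\begin{lemma}\label{kill}
There are a good wall and an admissible $\psi$ which induces zero on $H_*(Y,F_0)$.
\end{lemma}

\begin{proof}
Let $m=\lfloor n/2\rfloor$. Either half can be made $m$-connected relative to the wall: for $j=3,\dots,m$, apply Lemma \ref{discs} and then trade generators of $H_j$, by (a) or (b). Do this first for $Y$ and then for $Y'$.

\emph{The case $n=2m$.} By (d), $(Y,S)$ is $(m-1)$-connected. Apply Lemma \ref{discs} to $Y$ with $j=m$. The pair $(Y',S)$ remains $m$-connected. By \eqref{dual}, $H^i(Y,S)=0$ for $i>m$ and all coefficients. So $H_m(Y,S)$ is the only homology of $(Y,S)$, and it is projective. It is stably free, since compact ANRs have finite homotopy type \cite{We}. Make it free by trading small trivial $(m-1)$-handles; this preserves the conclusion of Lemma \ref{discs}. Now trade a basis, by (b). Then $H_*(Y,S)=0$, hence $H_*(Y,F_0)=0$, and $\psi=\psi_0$ works.

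\emph{The case $n=2m+1$.} Both halves are $m$-connected relative to $S$, and by (d) they remain so below. By \eqref{dual}, $\mathcal K=H_m(Y,F_0)$ is the only homology of $(Y,F_0)$. It is finitely generated and projective. The equivariant intersection number $\lambda$ identifies $H_{m+1}(Y,S)$ with its dual.

Apply Lemma \ref{discs} to $Y'$ with $j=m+1$. By the first isomorphism in \eqref{dual}, $\pi_mS^\circ\to\mathcal K$ is now onto. Then apply it to $Y$. We check that this surjectivity persists. The pair $(\nu^\circ,S_1^\circ)$ is $m$-connected, so $m$-spheres in $S^\circ$ can be moved into $S_1^\circ$. The kernel of $H_m(Y_1,F_0)\to H_m(Y,F_0)$ is the image of $H_{m+1}(\nu,S_1)$, which is generated by $\pi_{m+1}(\nu^\circ,S_1^\circ)$. So this kernel also consists of spheres in $S_1^\circ$.

We may work in a smooth manifold $W$, open in $M^\circ$ and disjoint from the side and the far wall, with $\partial W\to S^\circ$ a homotopy equivalence, for which the conclusion of Lemma \ref{discs} holds. For $n\geq7$ this follows from the product structure theorem \cite{KS}, starting from the smooth structure of $V\subset\R^n$. For $n=5$, remove thin tubes from $M$ and take a handle decomposition on $S$ \cite[9.1]{FQ}. Let $W$ be an open neighborhood of the handles of index at most $3$. The open $4$-manifold $\partial W$ is smoothable \cite[8.2]{FQ}, and its smoothing extends because $H^4(W,\partial W;\Z/2)=0$. In both cases $TW$ is stably trivial on $m$-spheres; for $n=5$ this holds because $w_2=0$.

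By the dual basis lemma, there are $a_i\in\pi_{m+1}(W,\partial W)$ and $b_i\in\pi_m(\partial W)$, finite in number, with
\begin{equation}\label{basis}
x=\sum_i\lambda(x,a_i)\,b_i\qquad\text{for all }x\in\mathcal K.
\end{equation}
In a small half-ball $O$ at $\partial W$, take a union $\delta$ of standard disjoint proper $m$-discs $\delta_i$, with linking $m$-spheres $\beta_i$. Let $Y^-=\overline{Y\setminus O}$, and let $\iota:Y\to Y^-$ be a homeomorphism which is the identity away from a slightly larger half-ball. The complement $Y^+$ of a thin open tubular neighborhood of $\delta$ is $Y^-$ with trivial $m$-handles attached. Thus $H_m(Y^+,F_0)=\mathcal K\oplus\bigoplus_i\Z\pi\,\beta_i$.

Change each $\delta_i\times[0,1]\subset W\times[0,1]$ by a boundary connected sum with $a_i$. By (b) we can make the result an embedded concordance $\mathcal C$, still equal to $\delta$ at both ends. Extend it by Theorem \ref{Hud}. The top of the extension is a homeomorphism $\theta$ of $(Y,\delta)$, compactly supported in $W$.

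The two inclusions $i_0,i_1$ of $Y\setminus\delta$ into $(Y\times[0,1])\setminus\mathcal C$ are then homotopy equivalences, and $i_1\theta\simeq i_0$. For a cycle $x$ in $(Y^-,F_0)$, the chain $x\times[0,1]$ meets the $i$th component of $\mathcal C$ with intersection number $\lambda(x,a_i)$. Deleting small normal discs at the intersection points shows that
\begin{equation}\label{trans}
\theta_*x=x+\sum_i\lambda(x,a_i)\,\beta_i ,
\end{equation}
for suitable orientations and base paths of the $\beta_i$. Take the tubular neighborhood so thin that $\theta\iota(Y)\subset Y^+$.

Next we define an embedding $\omega:Y^+\to Y\setminus S$ which equals $\psi_0$ on $Y^-$. The gap between $\psi_0(Y^-)$ and $S$ is a collar. In the part of this collar over $\partial W$, change the core of the $i$th trivial handle by a connected sum with $-b_i$. The new cores are disjointly embedded, by general position. The obstruction to extending the attaching framing lies in the stable group $\pi_{m-1}SO(m+1)$. It vanishes because $TW$ is stably trivial on $b_i$. Mapping the handles onto neighborhoods of the new cores defines $\omega$, and $\omega_*\beta_i=-b_i$.

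The embedding $\psi=\omega\theta\iota$ is admissible. By \eqref{basis} and \eqref{trans} it induces zero on $\mathcal K$.
\end{proof}

\subsection{Periodic collars}
By a \emph{bottom collar} we mean an open embedding $c:F\times[0,2)\to V\setminus F_1$ which is the identity on $F_0$ and vertical on the side. Any such collar can be straightened. Extend $c$ by the identity on $F\times[-1,0]$. Choose a homeomorphism $\vartheta:[0,2)\to[-1,2)$ equal to $y-1$ on $[0,1]$ and to $y$ near $2$. Then $c(x,y)\mapsto c(x,\vartheta(y))$ extends by the identity to a homeomorphism $V\to F\times[-1,b]$. It is vertical on $\partial V$ and sends $c(x,y)$ to $(x,y-1)$ for $y\leq1$.

\begin{proof}[Proof of Lemma \ref{block}]
Take $\psi$ from Lemma \ref{kill}. Let $U$ be the direct limit of copies of the manifold $Y\setminus S$ under $\psi$. It contains $Y$, and $\psi$ extends to a homeomorphism of $U$ whose iterates move every compact set into $Y\setminus S$.

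We have $\pi_1U=\pi$ and $H_*(U,F_0)=0$, so $F_0\to U$ is a homotopy equivalence. The end of $U$ is a stack of copies of the region between the good walls $\psi(S)$ and $S$. So it has a basis of neighborhoods with fundamental group $\pi$. By Theorem \ref{collar}, $U\cong F\times[0,\infty)$.

Scale the last coordinate so that $Y\subset F\times[0,1)$. Choose an iterate $\phi$ of $\psi$ which maps $F\times[0,2]$ into $Y\setminus S$. The restriction of $\phi$ to $F\times[0,2)$ is a bottom collar $c$, and
$$\phi(Y)\subset c(F\times[0,1)),\qquad Y_0:=c(F\times[0,1])\subset Y\setminus S .$$

Straightening $c$ gives a homeomorphism $\Lambda_0:V\to V$, vertical on $\partial V$, with $\Lambda_0c(x,y)=(x,by/2)$ for $y\leq1$. Straightening the collar $\phi c$ inside $Y_0$ gives a homeomorphism $\Xi:Y_0\to F\times[0,\frac b2+1]$, vertical on the side, with $\Xi\phi=\Lambda_0$ on $Y_0$ and $\Xi=\Lambda_0+1$ on $c(F\times1)$. Here integers are added to the last coordinate. Define
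$$\Lambda_\ell=\begin{cases}
\Lambda_0+\ell&\text{on }V\setminus Y_0,\\
\Xi\phi^{-i}+(\ell-1-i)&\text{on }\phi^i(Y_0)\setminus\phi^{i+1}(Y_0),\quad0\leq i<\ell,\\
\Lambda_0\phi^{-\ell}&\text{on }\phi^\ell(Y_0).
\end{cases}$$
The formulas match, and they give a homeomorphism onto $F\times[0,b+\ell]$ which is vertical on $\partial V$. Moreover
\begin{equation}\label{rec}
\Lambda_{\ell+1}\phi=\Lambda_\ell\ \text{ on }Y_0,\qquad
\Lambda_{\ell+1}=\Lambda_\ell+1\ \text{ off }\phi^\ell(Y_0).
\end{equation}

For small $\rho$, admissibility gives $Y\cap\phi^{-1}(\overline T(\rho))=Y\cap\overline T(\rho)$. On this set $\phi$ changes only $t$. It contracts each $I_\mu$ affinely towards its endpoint off $S$, and it is the identity elsewhere. So (1) follows from \eqref{rec}.

For (2), divide $I=I_\mu$ into $\phi^\ell(I)$ and the intervals $J_i=\overline{\phi^i(I)\setminus\phi^{i+1}(I)}$, $0\leq i<\ell$. By \eqref{rec},
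\begin{align*}
\Lambda_\ell&=\Lambda_1+(\ell-1)&&\text{over }J_0,\\
\Lambda_\ell\phi^{i-1}&=\Lambda_2+(\ell-i-1)&&\text{over }J_1,\text{ for }1\leq i<\ell,\\
\Lambda_\ell\phi^{\ell-1}&=\Lambda_1&&\text{over }\phi(I).
\end{align*}
Since $\phi^{i-1}$ maps $J_1$ affinely onto $J_i$, three maps for each $I_\mu$ make up the required list.
\end{proof}

This completes the proof of Theorem \ref{fold}, and with it of all the results in the introduction.

\section{Remarks and Open Questions}\label{open}
A triangulated $N$-manifold, $N\ge2$, is an $N$-regular Loewner space. By \cite{BHW}, the homeomorphisms of Corollary \ref{haupt} therefore preserve the dimension of almost every Ahlfors regular set. When $P'$ is Riemannian, they still send every exceptional simplex onto a set of dimension at least $N-2$.

\subsection{Global exponents}
Theorem \ref{sharp} is local. Patching charts by Theorem \ref{Sul} keeps quasisymmetry, but it loses track of the H\"older exponent.

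\begin{question}
Let $k$ be the least dimension of an exceptional simplex in a triangulation $P$ of $S^N$. Is $k/(N-2)$ the supremum of the H\"older exponents of homeomorphisms $P\to S^N$? Is it ever attained?
\end{question}

\subsection{General polyhedra}
Lemma \ref{clean} needs a smooth target, so our method is confined to manifolds.

\begin{question}
Are two homeomorphic compact polyhedra quasisymmetrically equivalent, provided their intrinsic topological stratification has no stratum of dimension four?
\end{question}

\end{document}
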